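# Infinitely Extended Kac Tables of All Logarithmic Minimal Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** The logarithmic minimal models $\mathcal{LM}(p,p')$ are Yang–Baxter integrable loop models on the square lattice. Pearce, Rasmussen and Villani constructed their $(r,s)$ boundary conditions on the strip. For critical dense polymers $\mathcal{LM}(1,2)$, at one value of the boundary field, they derived the Kac characters from conjectured selection rules. We prove these selection rules. We then prove that the Kac characters give the complete low-lying spectrum, with multiplicities, for every loop fugacity $-2<\beta<2$, all $r,s\ge1$ and general real boundary fields. In particular, we establish the conjectured relation $\rho=\lfloor rp'/p\rfloor$ between the seam width and the Kac label. The proof determines the conformal spectrum of the critical open XXZ chain with arbitrary real longitudinal boundary fields. Nothing is assumed about the positions of the Bethe roots or of the zeros of the transfer matrix eigenvalues.

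## 1 Introduction

Dense polymers and percolation are described by planar loop models with non-local degrees of freedom. They belong to the family $\mathcal{LM}(p,p')$ [1], with loop fugacity $\beta=2\cos\lambda$ and crossing parameter $\lambda=(p'-p)\pi/p'$. The spectra of these models on a strip are expected to fill an infinitely extended Kac table.

Pearce, Rasmussen and Villani [2] built the corresponding boundary conditions from two seams, of widths $\rho-1$ and $s-1$, and a boundary field $\xi$. For $\lambda=\pi/2$ and $\xi=\pi/4$, they obtained the Kac characters from an inversion identity together with empirical selection rules. Morin-Duchesne [3] had proved these rules for $\rho=1$. For the other models, it was conjectured in [2] that $\rho=\lfloor rp'/p\rfloor$ realizes the label $r$. Numerical and algebraic evidence was given in [4, 5].

The conformal spectra of the related XXZ and one-boundary Temperley–Lieb (TL) chains have long been predicted [6, 7, 8]. They have been computed by Bethe ansatz, given assumptions on the distribution of roots or on analyticity [9, 10, 11], and rigorously at the free-fermion point [12]. Rigorous work on the interacting case treats real solutions of the periodic Bethe equations [13, 14], the quantum transfer matrix [15] and the six-vertex height function in the plane [16]. We know of no earlier proof of the full conformal spectrum at general $\lambda$. The difficulty is that all low-lying eigenvalues must be accounted for, including those with complex roots.

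Here we show that a bound on the energy alone forces the roots to be regular enough for the scaled energy to be quantized. Multiplicities then cannot change when $\lambda$ is deformed to $\pi/2$.

Section 2 defines the models, and Section 3 states the main theorem. Section 4 contains the exact finite-size results, including the polymer selection rules. Section 5 deduces the main theorem from a quantization lemma. The equivalence with the XXZ chain is proved in Appendix A, and the quantization lemma in Appendices B and C.

## 2 Lattice Model

### 2.1 Double-row transfer matrix and link states

Fix $0<\lambda<\pi$ and integers $\rho,s\ge1$, with $N+\rho+s$ even. Write $[u]=\sin u/\sin\lambda$. Take the TL standard module with $N+\rho-1$ nodes and $s-1$ defects. Its quotient by the link states having a half-arc within the last $\rho-1$ nodes is the space $\mathcal V^{(N)}_{\rho,s}$ of [2], and

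$$\dim\mathcal V^{(N)}_{\rho,s}=\binom Nm-\binom N{m+s},\qquad m=\tfrac12(N+\rho-s).\tag{2.1}$$

Let $0<\xi<\pi$ with $\xi+\rho\lambda\notin\pi\mathbb Z$. The face and boundary operators are

$$X_j(u)=[\lambda-u]+[u]e_j,\qquad \mathsf K(u)=[u+\xi][u-\xi-\rho\lambda]+[2u]P,$$

$$P=\sum_{i=0}^{\rho-2}(-1)^i[(\rho-1-i)\lambda]\,e_Ne_{N+1}\cdots e_{N+i}.$$

The transfer matrix $\mathbf D(u)$ is obtained from $X_0\cdots X_{N-1}\mathsf KX_{N-1}\cdots X_0$ by closing the auxiliary strand $0$ on the left. By [2, Appendix A], it is the transfer matrix of that paper up to a scalar factor. Its Hamiltonian is

$$H=-\sum_{j=1}^{N-1}e_j+\frac{P}{[\xi][\xi+\rho\lambda]}.$$

### 2.2 Open XXZ chain

On $(\mathbb C^2)^{\otimes N}$, let $c_j=|0\rangle\langle1|_j$ and $n_j=c_j^\dagger c_j$. Let $\mathcal H_m$ be the sector $\sum n_j=m$. For $\xi_1,\xi_2\in(0,\pi)$, set

$$\mathsf H=\sum_{j=1}^{N-1}\Big(c_j^\dagger c_{j+1}+c_{j+1}^\dagger c_j-\cos\lambda\,(n_j-n_{j+1})^2\Big)-\sin\lambda\,(n_1\cot\xi_1+n_N\cot\xi_2).$$

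Let $R_j$ act on sites $j,j+1$ as $\sin(\lambda-u)$ on $|00\rangle,|11\rangle$, and as $\left(\begin{smallmatrix}\sin\lambda&-\sin u\\-\sin u&\sin\lambda\end{smallmatrix}\right)$ on $|10\rangle,|01\rangle$. With $x=i(\lambda/2-u)$, Sklyanin's transfer matrix is

$$\mathbf T(x)=(-1)^{N+1}\,\mathrm{tr}_0\big(k^+_0R_0\cdots R_{N-1}k^-_NR_{N-1}\cdots R_0\big),\tag{2.2}$$

$$k^+=\mathrm{diag}\big(\sin(\xi_1+\lambda-u),\sin(\xi_1-\lambda+u)\big),\qquad k^-=\mathrm{diag}\big(\sin(\xi_2-u),\sin(\xi_2+u)\big).$$

Define

$$\Phi(x)=\frac{\sinh(2x+i\lambda)}{\sinh2x}\,\sinh^{2N}\!\big(x+\tfrac{i\lambda}2\big)\prod_{b=1,2}\sinh\big(x+i\xi_b-\tfrac{i\lambda}2\big).$$

We use the following standard facts [17, 18].

- **(T1)** The $\mathbf T(x)$ commute and are polynomial in $\cosh2x$ of degree at most $N+1$. On $\mathcal H_m$, $(2e^{-x})^{2N+2}\mathbf T(x)\to2\cos(\xi_1+\xi_2+(N-2m)\lambda)$ as $x\to+\infty$.
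- **(T2)** $\mathbf T(x)=\Phi(x)$ at $x=i\lambda/2$ and at $x=i(\lambda+\pi)/2$.
- **(T3)** $\mathbf T(\frac{i\lambda}2+v)\mathbf T(\frac{i\lambda}2-v)=\Phi(\frac{i\lambda}2+v)\Phi(\frac{i\lambda}2-v)+O(v^{2N+2})$.
- **(T4)** $\mathbf T(x)=\Phi(x)\big(1-2u\mathsf H/\sin\lambda+O(u^2)\big)$.

Property (T3) is the homogeneous limit of the operator identity in [18, Section 3.2]. Indeed, with inhomogeneities $\theta_j$, the difference of the two products is even in $v$ and vanishes at $0,\pm\theta_1,\dots,\pm\theta_N$. Property (T4) extends to $\lambda=\pi/2$, because $(\mathbf T(x)-\Phi(x)-\Phi(-x))/\Phi(x)$ is jointly analytic in $\lambda$ and $u$ near $u=0$, by (T2).

For real $u$, the matrix (2.2) is real symmetric. Its eigenvalues $T(x)$ are therefore real polynomials in $\cosh 2x$. For imaginary $u$, $R_j/|\sin(\lambda-u)|$ is unitary, so

$$|T(x+i\lambda/2)|\le 2e^{2|x|}\,|\sinh(x+i\lambda)|^{2N},\qquad x\in\mathbb R.\tag{2.3}$$

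## 3 Conformal Spectra

The central charge, conformal weights and Kac characters are

$$c=1-\frac{6\lambda^2}{\pi(\pi-\lambda)},\qquad\Delta_{r,s}=\frac{(r\pi-s(\pi-\lambda))^2-\lambda^2}{4\pi(\pi-\lambda)},\qquad\chi_{r,s}(q)=q^{-\frac c{24}+\Delta_{r,s}}\frac{1-q^{rs}}{(q)_\infty},$$

where $(q)_\infty=\prod_{k\ge1}(1-q^k)$. The non-universal data are $v_s=\pi\sin\lambda/\lambda$ and

$$E_\infty=(2N+1)\varepsilon_{\lambda/2}+\varepsilon_{(\pi+\lambda)/2}-\varepsilon_0+\varepsilon_{\xi_1-\lambda/2}+\varepsilon_{\xi_2-\lambda/2},\tag{3.1}$$

$$\varepsilon_\gamma=-\frac{\sin\lambda}4\int_{\mathbb R}J_\gamma(k)\,dk,\qquad J_\gamma(k)=\frac{\sinh((\pi/2-\gamma)k)}{\sinh(\pi k/2)\cosh(\lambda k/2)}.$$

For the loop model we take

$$\xi_1=\pi-\xi,\qquad\xi_2\equiv\xi+\rho\lambda\pmod\pi,\qquad r=\Big\lceil\frac{\rho(\pi-\lambda)-\xi}\pi\Big\rceil.\tag{3.2}$$

**Main Theorem.** *Let $0<\lambda<\pi$, let $\rho,s,\xi$ be as in Section 2.1, and suppose $r\ge1$. On $\mathcal V^{(N)}_{\rho,s}$, the matrices $H$ and $\mathbf D(u)$ are simultaneously diagonalizable, and $H$ has real eigenvalues $E_0\le E_1\le\cdots$. Define $k_0\le k_1\le\cdots$ by $\sum_jq^{k_j}=(1-q^{rs})/(q)_\infty$. For every fixed $j$, as $N\to\infty$,*

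$$E_j=E_\infty+\frac{\pi v_s}N\Big(-\frac c{24}+\Delta_{r,s}+k_j+o(1)\Big).$$

*For $0<u<\lambda$ with $u\ne\frac\pi2,\lambda-\frac\pi2$, the corresponding eigenvalues of $\mathbf D(u)$ satisfy*

$$-\ln|D_j(u)|=2Nf_{bulk}+f_{bdy}+\frac{2\pi\sin(\pi u/\lambda)}N\Big(-\frac c{24}+\Delta_{r,s}+k_j+o(1)\Big),$$

*with $f_{bulk}$ and $f_{bdy}$ independent of $N$, $s$ and $j$. The limiting spectrum thus has generating function $\chi_{r,s}(q)$.*

The case $\lambda=\pi/2$, $\xi=\pi/4$ gives $r=\lceil\rho/2\rceil$. This is the result of [2], now unconditional.

For $\mathcal{LM}(p,p')$ with $\rho=\lfloor rp'/p\rfloor$, we have $(r-1)\pi+\lambda<\rho(\pi-\lambda)\le r\pi$. Every field $0<\xi\le\lambda$ therefore realizes the label $r$, which proves the closing conjecture of [2] for the spectra. The fields used in [4] give $r=\lceil\rho p/p'\rceil$, as observed there.

## 4 Exact Solution on a Finite Strip

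### 4.1 Equivalence with the XXZ chain

**Equivalence Proposition.** *Use the parameters (2.1) and (3.2). There is an embedding of $\mathcal V^{(N)}_{\rho,s}$ in $\mathcal H_m$ under which $H$ is the restriction of $\mathsf H$, and $\mathbf D(u)$ is the restriction of $\pm\mathbf T(x)/\sin^{2N+2}\lambda$. As multisets of joint eigenvalues,*

$$\operatorname{spec}\mathcal V^{(N)}_{\rho,s}=\operatorname{spec}\mathcal H_m-\operatorname{spec}\mathcal H_{m+s}.\tag{4.1}$$

The proof is in Appendix A. Spectral equivalences between one-boundary and diagonal chains were found in [19], and explained in [20] by moving a defect through the chain. Our proof uses that idea. Diagonalizability and reality follow at once. These were proved for $\rho=1$ in [21] and observed numerically for general $\rho$ in [4].

### 4.2 The $T$–$Q$ relation

Call the parameters *generic* if $\pi$, $\lambda$ and $\xi_1+\xi_2$ are linearly independent over $\mathbb Q$. We need Baxter's relation for every eigenvalue, and include the usual counting argument.

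**Lemma.** *For generic parameters and each eigenvalue $T$ on $\mathcal H_m$, there is a real polynomial $Q$ of degree $m$ in $\cosh2x$ such that*

$$T(x)Q(x)=\Phi(x)Q(x-i\lambda)\big(1+\mathfrak a(x)\big),\qquad\mathfrak a(x)=\frac{\Phi(-x)Q(x+i\lambda)}{\Phi(x)Q(x-i\lambda)}.\tag{4.2}$$

*Each root $w$ of $Q$ with $\operatorname{Re}w\ne0$ satisfies $Q(w\pm i\lambda)\ne0$ and $\mathfrak a(w)=-1$.*

**Proof.** For $\deg Q\le N$, the difference of the two sides of (4.2) is a polynomial in $\cosh2x$ of degree at most $2N+1$. By (T2), it vanishes at $\cosh2x=-\cos\lambda$.

Put $x=i\lambda/2+v$, and require the coefficients of $v,v^3,\dots,v^{2N-1}$ in $Q\sqrt{T/\Phi}$ to vanish. These $N$ linear conditions have a nonzero solution. By (T3), the difference then vanishes to order $2N+1$ at $\cosh2x=\cos\lambda$, so it is zero.

By (T1) and genericity, every nonzero solution has degree $m$. The solution is thus unique up to a factor and can be taken real.

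Suppose $w$ and one of $w\pm i\lambda$ were both roots, with $\operatorname{Re}w\ne0$. Then (4.2) would make all of $w+i\lambda\mathbb Z$ roots, which is impossible for irrational $\lambda/\pi$. $\square$

### 4.3 Selection rules for critical dense polymers

Let $\lambda=\pi/2$, $\xi=\pi/4$ and $y=\sin2u=\cosh 2x$. The normalized transfer matrix $\mathbf d(u)$ of [2] has $\mathbf d(0)=1$. It is proportional to $\mathbf D/y$ for even $\rho$, and to $\mathbf D/(y(1+y))$ for odd $\rho$. Put

$$\mathcal A=\big\{a\in\mathbb Z+\tfrac{s-1}2:\ -\tfrac N2<a\le\tfrac N2\big\},\qquad\epsilon_a=\sin\frac{\pi a}N.$$

A double-column configuration is a pair $L,R$ of subsets of $\mathcal A\cap(0,N/2)$. It is *admissible* if $|L|\le|R|$ and $L_i\le R_i$ when both are listed in decreasing order. Its eigenvalue is a product over the sites of both columns, with factor $1-\epsilon_ay$ at occupied sites and $1+\epsilon_ay$ at empty ones.

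For $j\ge1$, let $\mathcal C_j$ be the multiset of eigenvalues of admissible configurations with $|R|-|L|=j-1$. These are the $q$-Catalan blocks of [2]. Set $\mathcal C_0=0$, $\mathcal C_{-j}=-\mathcal C_j$, and

$$\mathcal S_r=\sum_{k=1}^s\mathcal C_{r+k-(s+1)/2}\quad(s\text{ odd}),\qquad\mathcal S_r=\sum_{k=1}^{s/2}\mathcal C_{r+2k-1-s/2}\quad(s\text{ even}).$$

**Selection Rules.** *For $\rho=2r$, the spectrum of $\mathbf d(u)$ is $\mathcal S_r$. For $\rho=2r-1$, it consists of $\mathcal S_r$ together with the elements of $\mathcal S_{r-1}$ multiplied by $(1-y)/(1+y)$.*

These are the rules conjectured in [2]. The last factor is absent from the eigenvalue formula there, and accounts for the term $q^{N/2}$ in the conjecture.

**Proof.** First allow arbitrary $\xi_1,\xi_2$, and identify spin states with exterior products. Each factor in (2.2) is a scalar times the map $\bigwedge M'$ induced by some matrix $M'$. So is their product. Its partial trace has entries

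$$\det M'_{I,J}+\det M'_{0I,0J}=(1+M'_{00})\det M_{I,J},$$

where $M$ is the Schur complement after adding $1$ to $M'_{00}$. Thus $\mathbf T=T_\emptyset\bigwedge M$, where $T_\emptyset=\Phi(x)+\Phi(-x)$ is the eigenvalue on $\mathcal H_0$.

On $\mathcal H_1$, $\mathsf H$ is a Jacobi matrix with simple eigenvalues $2\epsilon$. Take a limit of (4.2) from generic parameters. The corresponding eigenvalue of $M$ is then $Q(-y)/Q(y)$, with $Q$ now regarded as a polynomial in $y$ of degree at most one. By (T4), it equals $(1-\epsilon y)/(1+\epsilon y)$.

Polynomiality of $\mathbf T$ forces $T_\emptyset\propto y\prod(1+\epsilon y)$ if no $\epsilon$ vanishes, and hence always by continuity.

For $\xi=\pi/4$, the Jacobi matrix has boundary potentials $1$ and $(-1)^{\rho-1}$, and eigenvalues $2\epsilon_a$, $a\in\mathcal A$. The eigenvalues of $\mathbf T/y$ on $\mathcal H_m$ are therefore proportional to

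$$\prod_{a\in S}(1-\epsilon_ay)\prod_{a\notin S}(1+\epsilon_ay),\qquad S\subset\mathcal A,\quad|S|=m.$$

For $0<a<N/2$, put $a\in R$ if $a\in S$, and $a\in L$ if $-a\notin S$. Let $\mathcal D_j=\mathcal D_{-j}$ be the multiset of eigenvalues of all configurations with $|R|-|L|=j$. The subsets not containing $N/2$ contribute to (4.1) the multiset

$$\mathcal D_{r-\frac s2}-\mathcal D_{r+\frac s2}\quad(s\text{ even}),\qquad\mathcal D_{r-\frac{s+1}2}+\mathcal D_{r-\frac{s-1}2}-\mathcal D_{r+\frac{s-1}2}-\mathcal D_{r+\frac{s+1}2}\quad(s\text{ odd}).$$

The bijection of [2, Appendix C] exchanges the two columns above the first violation of admissibility. It preserves eigenvalues, so $\mathcal C_j=\mathcal D_{j-1}-\mathcal D_{j+1}$. Both expressions therefore equal $\mathcal S_r$.

Subsets containing $N/2$ occur only for odd $\rho$. They give $\mathcal S_{r-1}$ with the stated factor. $\square$

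## 5 Finite-Size Corrections

### 5.1 Quantization

Fix the integer $N-2m$. For an eigenvalue $E$ of $\mathsf H$ on $\mathcal H_m$, define

$$\mathcal E=\frac N{\pi v_s}(E-E_\infty),\qquad\pi\omega=(N-2m)(\pi-\lambda)+\pi-\xi_1-\xi_2,\qquad h(\omega)=\frac{\pi\omega^2}{4(\pi-\lambda)}.$$

**Quantization Lemma.** *Let $N\to\infty$ along a sequence, with generic parameters $(\lambda,\xi_1,\xi_2)$ converging in $(0,\pi)^3$. Take joint eigenvalues $(E,T)$ for which $\mathcal E$ is bounded. Then there is a bounded sequence of integers $k\ge0$ such that*

$$\mathcal E\in h(\omega+k)-\tfrac1{24}+\mathbb Z+o(1).\tag{5.1}$$

*Moreover, for $u$ as in the Main Theorem at the limiting $\lambda$,*

$$-\ln|T|=2Nf_1+f_2+\frac{2\pi\sin(\pi u/\lambda)}N\big(\mathcal E+o(1)\big),\tag{5.2}$$

*where $f_1,f_2$ are continuous functions of $u,\lambda,\xi_1,\xi_2$ alone.*

The proof is given in Appendices B and C.

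### 5.2 Conformal spectrum of the XXZ chain

**Theorem.** *Fix $(\lambda,\xi_1,\xi_2)\in(0,\pi)^3$ and $N-2m$. Define $l_0\le l_1\le\cdots$ by $\sum q^{l_j}=1/(q)_\infty$. The ordered eigenvalues of $\mathsf H$ on $\mathcal H_m$ satisfy $\mathcal E_j\to h(\omega)-\frac1{24}+l_j$ for every $j$.*

**Proof.** Like Yang and Yang [22], we deform to the free-fermion point. At $\lambda=\xi_1=\xi_2=\pi/2$, the one-particle energies are $-2\cos\frac{\pi a}{N+1}$ for $1\le a\le N$. Here $E_\infty=1-2(N+1)/\pi$ and $v_s=2$. The lowest eigenvalue is

$$1-\cos\frac{\pi(N-2m)}{2(N+1)}\Big/\sin\frac\pi{2(N+1)},$$

and the particle-hole excitations are labelled by partitions. The theorem follows at this point by Taylor expansion.

Spin reversal maps $(m,\xi_1,\xi_2,\omega)$ to $(N-m,\pi-\xi_1,\pi-\xi_2,-\omega)$. It preserves $\mathcal E$, because

$$\varepsilon_{\pi-\xi_b-\lambda/2}-\varepsilon_{\xi_b-\lambda/2}=\sin\lambda\cot\xi_b.$$

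Apply (5.1) to a sequence and to its reversal, and pass to a subsequence. At the limiting parameters we obtain integers $k,k'\ge0$ with

$$h(\omega+k)-h(\omega-k')=\frac{\pi(k+k')(2\omega+k-k')}{4(\pi-\lambda)}\in\mathbb Z.$$

Hence $k=0$, unless $\pi(2\omega+n)\in(\pi-\lambda)\mathbb Q$ for some integer $n$. These exceptional parameters form countably many planes.

Join the free-fermion point to the given parameters by two segments, through a point lying on none of these planes. This path contains only countably many exceptional points. On the path, consider the continuous function

$$F_N=\mathcal E_j-h(\omega)+\tfrac1{24}.$$

It tends to $l_j$ at the initial point. Suppose it does not at the final point. Then, for infinitely many $N$, it takes every value in a fixed interval $I$ of positive length.

Given $a\in I$, choose points with $F_N=a$ and pass to a convergent subsequence. Perturb these points to generic parameters, changing $F_N$ by $o(1)$. By (5.1), either $a\in\mathbb Z$, or $a\in h(\omega+k)-h(\omega)+\mathbb Z$ at an exceptional point of the path. This makes $I$ countable, a contradiction. $\square$

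### 5.3 Proof of the Main Theorem

By (3.2), $r\pi=\rho(\pi-\lambda)-\xi+\xi_2$. The sectors $\mathcal H_m$ and $\mathcal H_{m+s}$ therefore have

$$\pi\omega=\pm s(\pi-\lambda)-r\pi,\qquad h(\omega)-\tfrac1{24}=-\tfrac c{24}+\Delta_{r,\pm s}.$$

They have the same $E_\infty$, and $\Delta_{r,-s}=\Delta_{r,s}+rs$. Subtracting their limiting spectra as in (4.1) proves the statement for $H$.

The statement for $\mathbf D(u)$ follows from (5.2). For each $N$, we apply it at generic parameters so close to the given ones that all terms change by $o(1/N)$. $\square$

## 6 Conclusion

The Kac boundary conditions produce the Kac characters in every logarithmic minimal model, and also at irrational $\lambda/\pi$. For critical dense polymers, the complete spectrum is now established at every finite width.

The convergence proved here is level by level, and the argument gives no rate. It also does not construct a limiting Virasoro action, so the module structures conjectured in [5] are not addressed.

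## Appendix A: Proof of the Equivalence Proposition

### A.1 From link states to spins

Put $\mathfrak q=e^{i\lambda}$. Let $e_j$ act as $\left(\begin{smallmatrix}\mathfrak q&-1\\-1&\mathfrak q^{-1}\end{smallmatrix}\right)$ on $|10\rangle,|01\rangle$, and as zero on $|00\rangle,|11\rangle$. Define

$$A_j=A_{j-1}\mathfrak q^{2n_j-1}+c_j,\qquad P_j(\theta)=[\theta]n_j+e^{-i\theta}c_j^\dagger A_{j-1},$$

with $A=0$ on the empty chain. The operator $A_j$ is a generator of $U_{\mathfrak q}(sl_2)$ and commutes with $e_i$ for $i<j$ [7].

Send a link state on $N+k$ nodes, where $k=\rho-1$, to

$$w=\prod_{\text{arcs }i<j}(-1)^i(\mathfrak qc_i^\dagger-c_j^\dagger)\,|0\cdots0\rangle.$$

This is the usual TL homomorphism (see [3]), and $A_{N+k}w=0$. Let $\iota w\in\mathcal H_m$ be the component in which the seam is empty. It vanishes if an arc lies within the seam. The other link states have independent images, since their leading terms record the left ends of the arcs. So $\iota$ embeds $\mathcal V^{(N)}_{\rho,s}$ for every $\lambda$.

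Let $w_l$ be the component of $w$ in which $l$ is the only occupied site among $N,\dots,N+k$. Let $w_\emptyset$ be the component in which none is occupied. Then

$$\iota(e_N\cdots e_{N+i}w)=(-1)^i(\mathfrak qw_{N+i}-w_{N+i+1})\otimes|1\rangle,$$

and hence

$$\iota(Pw)=\Big(\mathfrak q[k\lambda]w_N-\sum_{i=1}^k\mathfrak q^{i-k}w_{N+i}\Big)\otimes|1\rangle.$$

The equation $A_{N+k}w=0$ gives $\mathfrak q^{-\rho}A_{N-1}w_\emptyset+\sum_{i=0}^k\mathfrak q^{i-k}w_{N+i}=0$. Therefore $\iota P=P_N(\rho\lambda)\iota$.

Let $\mathbf D_{\xi_1,\xi_2}$ be the operator on spin states defined like $\mathbf D$, with

$$\mathsf K=[\xi_1-u][\xi_2-u]+[2u]P_N(\xi_1+\xi_2).$$

Closing strand $0$ means adjoining sites $-1,0$ in the state $\mathfrak q|10\rangle-|01\rangle$, and finally contracting with $\langle10|-\mathfrak q^{-1}\langle01|$. The operator $A_0$ of these two sites kills both the vector and the covector.

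Take $(\xi_1,\xi_2)=(-\xi,\xi+\rho\lambda)$. Shifts by $\pi$ only affect an overall sign. Then $\mathbf D$ is the restriction of $\mathbf D_{\xi_1,\xi_2}$ to the image of $\iota$.

This image is killed by $A_N^\rho$, since bulk arcs are $U_{\mathfrak q}(sl_2)$ singlets and at most $\rho-1$ other particles remain. If $\mathfrak q$ is not a root of unity, $A_N^\rho:\mathcal H_m\to\mathcal H_{m-\rho}$ is onto, because the weights satisfy $|s-\rho|\le s+\rho$. By (2.1), its kernel is then exactly the image of $\iota$.

As a matrix on site $N$, with $a=A_{N-1}$,

$$A_N^\rho=\begin{pmatrix}\mathfrak q^{-\rho}a^\rho&[\rho\lambda]a^{\rho-1}\\0&\mathfrak q^\rho a^\rho\end{pmatrix},\qquad\text{so}\qquad A_N^\rho P_N(\rho\lambda)=\big(P_N(-\rho\lambda)+[\rho\lambda]\big)A_N^\rho.$$

Since $[\xi_1-u][\xi_2-u]+[2u][\xi_1+\xi_2]=[\xi_1+u][\xi_2+u]$, it follows that

$$A_N^\rho\,\mathbf D_{\xi_1,\xi_2}=\mathbf D_{-\xi_1,-\xi_2}\,A_N^\rho.\tag{A.1}$$

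### A.2 The similarity transformation

Set $U_j(\theta)=1-n_j+e^{-i\theta}P_j(\theta)$. Write $\gamma=e^{-2i\theta}$, $\alpha=(1-\gamma)/(\mathfrak q-\mathfrak q^{-1})$ and $a=A_{j-1}$. In the basis $00,10,01,11$,

$$U_j(\theta)U_{j+1}(\theta')=\begin{pmatrix}1&0&0&0\\\gamma a&\alpha&0&0\\\mathfrak q^{-1}\gamma'a&\gamma'&\alpha'&0\\\mathfrak q^{-1}\gamma\gamma'a^2&\gamma'(\mathfrak q\alpha+\gamma)a&\alpha'\gamma a&\alpha\alpha'\end{pmatrix}.$$

In this basis $X_j(u)$ has diagonal blocks $[\lambda-u]$, $\left(\begin{smallmatrix}e^{iu}&-[u]\\-[u]&e^{-iu}\end{smallmatrix}\right)$ and $[\lambda-u]$. Direct multiplication gives

$$X_j(\theta-\theta')U_j(\theta)U_{j+1}(\theta')=U_j(\theta')U_{j+1}(\theta)X_j(\theta-\theta'),$$

$$U_N(\xi_1-u)\,\mathsf K=\frac{[\xi_1-u]}{\sin\lambda}\,e^{2iun_N}k_N^-\,U_N(\xi_1+u).$$

Also, $X_j$ commutes with $U_l$ for $l\ne j,j+1$. With the invertible operator $\mathsf G=U_1(\xi_1)\cdots U_N(\xi_1)$, we obtain

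$$\mathsf G\,X_0\cdots \mathsf K\cdots X_0\,\mathsf G^{-1}=\frac{[\xi_1-u]}{\sin\lambda}\,U_0(\xi_1-u)^{-1}\,X_0\cdots e^{2iun_N}k_N^-\cdots X_0\,U_0(\xi_1+u).$$

Now close strand $0$. The factors $\mathsf G^{\pm1}$ pass through the closure, because $A_0$ kills the closing vectors. The two factors $U_0$, together with $[\xi_1-u]$, turn the closure into a trace over site $0$ with weight $e^{-2iun_0}k_0^+/\sin\lambda$. The phases cancel, since

$$\sin\lambda\,X_j=e^{iun_j}R_je^{-iun_{j+1}}=e^{-iun_{j+1}}R_je^{iun_j}.$$

Hence $\mathsf G\,\mathbf D_{\xi_1,\xi_2}\mathsf G^{-1}=(-1)^{N+1}\mathbf T/\sin^{2N+2}\lambda$.

For $\lambda\ne\pi/2$, the first order in $u$ identifies the two Hamiltonians up to a constant. The constant is zero because both vanish on $\mathcal H_0$. Continuity covers $\lambda=\pi/2$. The required embedding is $\mathsf G\iota$.

Finally, spin reversal identifies $\mathbf T$ at $(-\xi_1,-\xi_2)$ on $\mathcal H_{m-\rho}$ with $\mathbf T$ at $(\xi_1,\xi_2)$ on $\mathcal H_{m+s}$. So (A.1) proves (4.1) for irrational $\lambda/\pi$. Continuity proves it in general. $\square$

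## Appendix B: Estimates for Low-Lying Eigenvalues

In Appendices B and C we work along a sequence as in the Quantization Lemma, with $N$ large. The positive constants $\delta,C$ are independent of $N$ and may change from line to line. Put $\mu=\pi/\lambda$ and

$$\sigma(x)=\frac N{\lambda\cosh\mu x},\qquad Z(x)=\frac{\lambda\sigma(x)}{2\pi},\qquad L_y(x)=\ln|\sinh(x+iy)|,\qquad K_y=\frac1\pi\partial_yL_y.$$

For $0<y<\pi$, the Fourier transforms are

$$\hat K_y(k)=\frac{\sinh((\pi/2-y)k)}{\sinh(\pi k/2)},\qquad\hat\sigma(k)=\frac N{\cosh(\lambda k/2)},$$

so

$$\sigma+K_\lambda*\sigma=2NK_{\lambda/2}.\tag{B.1}$$

### B.1 The distribution of roots

The $2m$ roots $w$ of $Q$ on $\mathbb C/i\pi\mathbb Z$ are symmetric under negation and conjugation. Let $d(w)$ be the distance of $w$ from the real line. Define

$$\nu=\sum_w\delta_w-\sigma(x)dx,\qquad W(x)=\int\ln|\sinh(x-w)|\,d\nu(w),\qquad V(x)=W(x-i\lambda)-W(x).$$

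Replace each $\delta_w$ by its harmonic measure in the strip $0<\operatorname{Im}x<\pi$, identifying both edges with $\mathbb R$. This probability measure is symmetric about $\operatorname{Re}w$ and has variance at most $\pi d(w)$. Its mass beyond distance $L\ge1$ is at most $Cd(w)e^{-L}$.

The result is a measure $\tilde\nu\ge-\sigma\,dx$ on $\mathbb R$. For real $x$ and $0\le y\le\pi$,

$$W(x+iy)=L_y*\tilde\nu(x)-G_y(x),\tag{B.2}$$

$$G_y(x)=\frac12\sum_w\ln\Big(1+\frac{2\sin y\,\sin\operatorname{Im}w}{\cosh(x-\operatorname{Re}w)-\cos(y-\operatorname{Im}w)}\Big)\ge0,$$

where $0\le\operatorname{Im}w<\pi$. For $y$ in a compact subset of $(0,\pi)$, each summand has $L^1$ and $L^2$ norm at most $Cd(w)$. It is at least $\delta\,d(w)$ within distance $1$ of $\operatorname{Re}w$.

Introduce the probability densities $\ell=(L_\lambda-L_0)/(\lambda(\pi-\lambda))$ and $\chi=\mu e^{-2\mu|x|}$. We measure the irregularity of the roots by

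$$f=\chi*\ell*\tilde\nu,\qquad\mathcal N=1+\|f\|_1+\sum_wd(w).$$

Trivially $\mathcal N\le CN$. Our aim is to prove $\mathcal N\le C$. We have

$$\hat\ell(k)\propto\frac{\sinh(\lambda k/2)\sinh((\pi-\lambda)k/2)}{k\sinh(\pi k/2)},$$

so division by $\hat\chi\hat\ell$ preserves the Schwartz class. For each Schwartz function $\phi$ there is thus a Schwartz function $\phi^\sharp$ with

$$\phi*\tilde\nu=\phi^\sharp*f,\qquad\text{and hence}\qquad\|\phi*\tilde\nu\|_\infty\le C_\phi\,\mathcal N.\tag{B.3}$$

### B.2 Normalization

The variable $Z$ identifies even holomorphic functions on $|\operatorname{Im}x|<\lambda/2$ with holomorphic functions on $\operatorname{Re}Z>0$. It sends $i\lambda/2$ to $\infty$.

Let $\kappa$ be an even, zero-free holomorphic function on this strip, with $\ln|\kappa|$ the Poisson integral of the values $\ln|\Phi(x+i\lambda/2)|$ placed on both edges. Put $B_a=(Z-a)/(Z+\bar a)$ and $x_*=i(\pi-\lambda)/2$. Set $Z_*=Z(x_*)$ if $\lambda>\pi/2$, and $Z_*=0$ otherwise.

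The function $\ln|\Phi/(\kappa B_{Z_*})|$ vanishes on the upper edge. A factor $\sinh(x+i\gamma)$ of $\Phi$ contributes to its normal derivative there a function with Fourier transform $\pi J_\gamma$. This follows from $\hat K_y$ and the Poisson multiplier $\cosh(ky)/\cosh(k\lambda/2)$. Here $B_{Z_*}$ is counted with the factor $\gamma=(\pi+\lambda)/2$, whose zero $x_*$ it cancels when $\lambda>\pi/2$.

Summing these contributions at $i\lambda/2$ and using (T4) gives

$$\ln|T/(\kappa B_{Z_*})|=-\mathcal E/Z+O_N(Z^{-2}),\qquad Z\to+\infty.\tag{B.4}$$

This is the origin of (3.1).

For $0\le y\le\lambda/2$, the $2N$ bulk factors contribute $(L_y-L_{\lambda-y})*\sigma$ to $\ln|\Phi/\kappa|$, since the two harmonic functions have the same Cauchy data on the upper edge. Call the contribution of the remaining factors $b$. It has three properties:

1. It is bounded in $L^1(\mathbb R)$.
2. It is $O(e^{-\delta|\operatorname{Re}x|})$ for $|\operatorname{Re}x|\ge2$.
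3. For $\max(0,\frac\lambda2-\xi_1,\frac\lambda2-\xi_2)<y<\frac\lambda2$,

$$\int b(x+iy)\,dx=(\lambda-2y)(\xi_1+\xi_2-\pi).\tag{B.5}$$

For the last property, $b$ is harmonic in this range, so the integral is linear in $y$. Its slope is the signed sum of the numbers $\pi J_\gamma(0)=\pi-2\gamma$.

### B.3 An inversion relation with error bounds

By (4.2), the function

$$Y(v)=\frac{T(\frac{i\lambda}2+v)T(\frac{i\lambda}2-v)}{\Phi(\frac{i\lambda}2+v)\Phi(\frac{i\lambda}2-v)}-1$$

equals $(1+\mathfrak a(\frac{i\lambda}2+v))(1+\mathfrak a(\frac{i\lambda}2-v))-1$.

Near $v=0$ we have $|T|\le C^N$. In the sector $|\operatorname{Im}v|\le|\operatorname{Re}v|$, the denominator has modulus at least $C^{-N}|v|^2$. By (T3) and the Schwarz lemma, there is a constant $v_0>0$ with

$$|Y(v)|\le(|v|/4v_0)^{2N},\qquad|\operatorname{Im}v|\le|\operatorname{Re}v|\le v_0.\tag{B.6}$$

Fix a positive constant $\eta<\frac18\min(\lambda,\pi-\lambda,v_0)$.

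**Lemma.** *For real $x$ and $\eta\le y\le\lambda/2+\eta$,*

$$\ln|\mathfrak a(x+iy)|\le-\delta\sigma(x)+C\mathcal N+g_y(x),\qquad\|g_y\|_1+\|g_y\|_2\le C\mathcal N.\tag{B.7}$$

*Here $g_y$ is $G_{\lambda-y}$ plus a nonnegative function that is bounded for $|x|\ge1$.*

**Proof.** We split $\ln|\mathfrak a|$ into three parts. The boundary factors of $\Phi$ give the extra term in $g_y$.

Next take the bulk factors, with the roots replaced by the density $\sigma$. With $y'=\max(0,y+\lambda-\pi)$, they give

$$-2N\Big(\operatorname{artanh}\frac{\sin\mu y}{\cosh\mu x}-\operatorname{artanh}\frac{\sin\mu y'}{\cosh\mu x}\Big)\le-2\delta\sigma(x).$$

Indeed, this part vanishes at $y=0$ with $y$-derivative $-2\pi\sigma$, by (B.1). Off the imaginary axis it is harmonic, except for a jump $2\pi\sigma$ in that derivative at $y=\pi-\lambda$.

By (B.2), the remaining part is at most $(L_{\lambda+y}-L_{\lambda-y})*\tilde\nu+G_{\lambda-y}$. Fix a small $\epsilon>0$. If $|\lambda+y-\pi|\ge\epsilon$, the kernel is Schwartz and (B.3) applies.

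Otherwise, replace $L_{\lambda+y}$ by $L_\epsilon$. The difference $L_\epsilon-L_{\lambda+y}$ is nonnegative, with integral at most $\pi\epsilon$. Split it smoothly into a part supported in $[-1,1]$ and a Schwartz part. As $\tilde\nu\ge-\sigma$, the replacement costs at most $C\epsilon\sigma+C\mathcal N$. Choose $\epsilon$ with $C\epsilon<\delta$. $\square$

For $|\operatorname{Re}v|\ge v_0$ and $|\operatorname{Im}v|\le\eta/2$, apply the sub-mean-value inequality to $\ln|Y|$ on a disc of radius $\eta/2$. By (B.7), $\ln|Y(v)|\le C\mathcal N-\delta\sigma(\operatorname{Re}v)$. Together with (B.6), this gives, for $Z=Z(i\lambda/2+v)$,

$$|Y(v)|\le|Z|^{-3}\quad\text{if}\quad|Z|\ge C\mathcal N\ \text{ and }\ |\operatorname{Im}v|\le\min(|\operatorname{Re}v|,\eta/2).\tag{B.8}$$

### B.4 The zeros of $T$

Regard $t_0=T/\kappa$ as a function of $Z$. On the boundary, $|t_0|^2=1+Y$. Hence $|t_0|\le C$ there, by (2.3) and (B.6). Then (B.8) gives

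$$\int\ln^+|t_0(i\tau)|\,d\tau\le C\mathcal N.$$

By (T1), $|t_0|$ has a nonzero limit at $Z=0$. So $t_0$ has finitely many zeros $Z_i$ in the half-plane, and

$$\ln|t_0(Z)|=\sum_i\ln|B_{Z_i}(Z)|+\frac1\pi\int\frac{\operatorname{Re}Z}{|Z-i\tau|^2}\ln|t_0(i\tau)|\,d\tau.\tag{B.9}$$

Comparison with (B.4) yields

$$\mathcal E+2Z_*=2\sum_i\operatorname{Re}Z_i-\frac1\pi\int\ln|t_0(i\tau)|\,d\tau.\tag{B.10}$$

For $\lambda>\pi/2$, we claim that some zero $Z_0$ satisfies $Z_0=Z_*+O(e^{-\delta N})$.

Let $\kappa_1$ be defined like $\kappa$, from the boundary modulus $|\sinh(x+i\lambda)|$. By (T2), $T(x_*)=\Phi(-x_*)$. Hence

$$|t_0(Z_*)|\le C\theta^{2N},\qquad\theta=|\sinh(x_*-i\lambda/2)/\kappa_1(x_*)|.$$

The maximum principle gives $\theta\le1-\delta$, and $|\kappa_1|\ge\sin\lambda$ gives $\theta\le|\cot\lambda|$.

Now $\delta N\le Z_*\le CN/|\cos\lambda|$ and $\mathcal N\le CN$. So (B.10) bounds both $\sum\operatorname{Re}Z_i$ and $\int|\ln|t_0||$ by $CZ_*$. At most $C$ zeros lie within $Z_*/2$ of $Z_*$, and all other terms of (B.9) at $Z_*$ sum to at least $-C$. Some zero is therefore within $CZ_*\theta^{\delta N}$ of $Z_*$. This proves the claim, uniformly as $\lambda\downarrow\pi/2$.

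For $\lambda<\pi/2$ set $Z_0=0$. In both cases put $t=t_0/B_{Z_0}$, and denote its zeros by $Z_i$, $i\ge1$. Absorb $\ln|B_{Z_*}/B_{Z_0}|$ into $b$. This preserves the three properties of $b$, with an error $o(1)$ in (B.5). From (4.2) and (B.10),

$$\ln|t|=V+b+\ln|1+\mathfrak a|\qquad(0\le\operatorname{Im}x\le\lambda/2),\tag{B.11}$$

$$\sum_{i\ge1}\operatorname{Re}Z_i+\int\big|\ln|t(i\tau)|\big|\,d\tau\le C\mathcal N.\tag{B.12}$$

For a real interval $I$ of length at most $1$, let $\sigma_I=\min_I\sigma$. On the real axis,

$$-\ln|B_a|=\tfrac12\ln\big(1+4Z\operatorname{Re}a/|Z-a|^2\big),$$

whose integral over $I$ is at most $C\operatorname{Re}a/\sigma_I$. So (B.9) and (B.12) give

$$\int_I\big|\ln|t|\big|\,dx\le C\mathcal N/\sigma_I.\tag{B.13}$$

### B.5 Boundedness of $\mathcal N$

**Lemma.** *For every such interval,*

$$\int_I\ln|1+\mathfrak a|\,dx\le C\min\big(1,\mathcal N\sigma_I^{-1/2}\big).\tag{B.14}$$

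**Proof.** On the real axis $\mathfrak a=e^{2\pi i\theta}$ with $\theta$ real, so the integrand is at most $\ln2$. We may thus assume $\mathcal N\le\delta\sigma_I^{1/2}$.

By (B.1), $\theta'=\sigma-K_\lambda*\nu+O(1/|x|)$. Replace $\nu$ by $\tilde\nu$ and use (B.3). Each root with $d(w)\le\eta$ causes an error $O(d(w))$ in $\theta'$ and $\theta''$.

There are at most $C\mathcal N$ other roots. Delete intervals of radius $\sigma_I^{-1/2}$ around their real parts and around $0$. This costs at most $C\mathcal N\sigma_I^{-1/2}$. At most $C\mathcal N$ intervals remain, and on them $\theta'\ge\sigma_I/2$ and $|\theta''|\le C\mathcal N\sigma_I$.

The periodic function $\ln|2\cos\pi\theta|$ has mean zero, and hence a bounded primitive. Integration by parts bounds the remaining integral by $C\mathcal N/\sigma_I$. $\square$

**Proposition.** $\mathcal N\le C$.

**Proof.** The total mass $\int f=2m-N$ is fixed. We bound the negative part in the bulk using (B.11), and in the tails using $\tilde\nu\ge-\sigma$.

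Let $L$ be a large constant, on which $C$ will not depend. Define $X>0$ by $\sigma(X)=L$. On the real axis, $V=\lambda(\pi-\lambda)\ell*\tilde\nu-G_\lambda$.

Convolve (B.11) with $\chi$, which is a positive superposition of indicator functions of intervals. By (B.13) and (B.14), there is $F\ge0$ with

$$f\ge\delta\,\chi*G_\lambda-F,\qquad\int_{-X}^XF\le C\big(1+\ln\mathcal N+\mathcal N/L\big).\tag{B.15}$$

For the tails, let $\ell_0$ be the probability density proportional to $\ln\coth\mu|x|$. It decays faster than $\sigma$, so

$$f_0:=\chi*\ell_0*\tilde\nu\ge-\chi*\ell_0*\sigma\ge-C\sigma.\tag{B.16}$$

Since $\hat\ell_0\propto\tanh(\lambda k/4)/k$, the ratio $\hat\ell/\hat\ell_0$ and its inverse are constants plus Schwartz functions. Thus $f$ and $f_0$ are convolutions of each other with signed measures of mass one, bounded variation and bounded first absolute moment.

Let $\phi$ equal $1$ on $|x|\le X-L$, vanish for $|x|\ge X$, and be linear in between. Multiplication by $\phi$ commutes with these convolutions up to an operator of norm $C/L$ on $L^1$. Consequently,

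$$\int\phi f+\int(1-\phi)f_0=2m-N+O(\mathcal N/L),$$

$$\|(1-\phi)f\|_1\le C\|(1-\phi)f_0\|_1+C\mathcal N/L.$$

Combining the first relation with (B.15) and (B.16) gives

$$\int\phi\,(|f|+\chi*G_\lambda)+\int(1-\phi)|f_0|\le C\big(Le^{\mu L}+\ln\mathcal N+\mathcal N/L\big).$$

By the second relation, the same bound holds for $\|f\|_1$.

It also holds for $\sum d(w)$. A root with $\phi(\operatorname{Re}w)\ge\frac12$ contributes at least $\delta\,d(w)$ to $\int\phi\,\chi*G_\lambda$. Any other root contributes at least $\delta$ to $\int(1-\phi)(f_0+\chi*\ell_0*\sigma)$.

Hence $\mathcal N\le C(Le^{\mu L}+\ln\mathcal N+\mathcal N/L)$. Taking $L>2C$ proves the proposition. $\square$

It follows that the zeros of $t$ are bounded in the $Z$-plane. Indeed, (B.8) excludes large zeros in the region where it applies. Outside that region and its mirror image, $\operatorname{Re}Z\ge\delta|Z|$ and (B.12) applies.

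Also, $\ln|t(i\tau)|=O(|\tau|^{-3})$ for $|\tau|\ge C$. Expanding (B.9) now gives, uniformly for $\operatorname{Re}Z\ge0$ and $|Z|\ge C$,

$$\ln|t|=-(\mathcal E+o(1))\operatorname{Re}Z^{-1}+O(|Z|^{-2}).\tag{B.17}$$

At $x=i(\lambda/2-u)$ we have $Z^{-1}=2\pi\sin(\mu u)/N$. The function $\ln|\kappa|$ is affine in $N$, and $B_{Z_*}$ is independent of $N$ as a function of $x$. This proves (5.2).

## Appendix C: Proof of the Quantization Condition

We sum the logarithmic Bethe equations to the right of a suitable cut, and evaluate the sum in two ways. The calculation plays the role of the dilogarithm identity of [9]. Sums of smooth test functions over Bethe roots are also the basis of [10].

### C.1 Choice of a window

Let $X>0$ now satisfy $\sigma(X)=1$. The measure $|f|dx+\sum d(w)\delta_{\operatorname{Re}w}$ has bounded mass. We can therefore choose

$$\Lambda\in[X-2\sqrt{\ln N},\,X-\sqrt{\ln N}]$$

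so that its mass within distance $(\ln N)^{1/4}$ of $\Lambda$ is $o(1)$. Then $\sigma(\Lambda)\to\infty$, $\sigma(\Lambda)=N^{o(1)}$ and $e^{-\Lambda}\le N^{-\delta}$.

Suppose $F(\Lambda+\cdot)$ lies in a bounded set of Schwartz functions. Suppose also that, at the roots,

$$|F(w)-F(\operatorname{Re}w)|\le Cd(w)e^{-\delta|\operatorname{Re}w-\Lambda|}.$$

Then (B.3) and the bounds on harmonic measure give, uniformly in $F$,

$$\int F\,d\tilde\nu=o(1),\qquad\int F\,d\nu=o(1).\tag{C.1}$$

Roots near $\Lambda$ have $d(w)=o(1)$. So (C.1) applies to $F=K_\lambda(x-\cdot)$ and gives

$$\frac1{2\pi i}\frac{\mathfrak a'(x)}{\mathfrak a(x)}=\sigma(x)+o(1),\qquad|\operatorname{Re}x-\Lambda|\le4,\quad|\operatorname{Im}x|\le2\eta.\tag{C.2}$$

In this rectangle, $|\mathfrak a|<1$ above the real axis and $|\mathfrak a|>1$ below it. All roots with $|\operatorname{Re}w-\Lambda|\le4$ are therefore real. As $T\ne0$ there, they are simple and exhaust the solutions of $\mathfrak a=-1$. In particular, $\nu$ is supported on

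$$\Omega=\mathbb R\cup\{|\operatorname{Re}w-\Lambda|>2\}.$$

Let $\zeta$ be a fixed smooth step function of $\operatorname{Re}x-\Lambda$, rising from $0$ to $1$ on the *window* $[\Lambda-1,\Lambda+1]$. Put

$$D=\int\zeta\,d\nu,\qquad\psi(x)=\int_x^\infty\sigma=\frac{2N}\pi\arctan e^{-\mu x},\qquad\vartheta(x)=\int_x^\infty K_\lambda,\qquad\alpha=1-\frac{2\lambda}\pi.$$

By (C.1), $D=\int\zeta f+o(1)$, which is bounded.

Continue $\vartheta$ analytically to the half-cylinders $\pm\operatorname{Re}x>0$. Then

$$\frac{\sinh(x+i\lambda)}{\sinh(x-i\lambda)}=e^{2i\lambda+2\pi i\vartheta(x)},\qquad\vartheta(x)+\vartheta(-x)=\alpha.$$

For ordered pairs of roots with equal positive real parts, choose values of $\vartheta(w-w')$ that respect both relations.

Let $p(x)$ be $\frac1{2\pi i}\ln(\Phi(-x)/\Phi(x))$ minus its limit at $+\infty$, on $\operatorname{Re}x>0$. The counting function

$$z(x)=p(x)+\sum_w\vartheta(x-w)$$

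satisfies $\mathfrak a=e^{2\pi i(\omega+z)}$. Hence $z(w)\in\mathbb Z+\frac12-\omega$ at every root with $\operatorname{Re}w>0$. In the window, (B.1) and (C.1) give

$$z=-\psi+\vartheta*\nu+O(e^{-2\Lambda}),\qquad\vartheta*\nu=\alpha D+o(1).\tag{C.3}$$

We now evaluate $\Sigma=\sum_w\zeta(w)z(w)$.

### C.2 First evaluation

For $x$ in the window, let $n(x)$ count the roots with $\operatorname{Re}w>x$. Let $\mathsf s(x)$ be $z(x)+\omega$ minus its nearest integer. Both functions drop by one at each root. So there is an integer $k$ with

$$z+n=\mathsf s-\omega',\qquad\omega'=\omega+k.\tag{C.4}$$

The quantity

$$M=\sum_{\operatorname{Re}w>x}z(w)+\tfrac12n^2+\omega'n$$

is an integer, by the Bethe equations. By (C.4), it does not change when $x$ crosses a root. Integrating against $\zeta'$ gives

$$\Sigma=M+\tfrac12\omega'^2-\tfrac12\int\zeta'(\mathsf s-z)^2.$$

The functions $\mathsf s$ and $\mathsf s^2-\frac1{12}$ are periodic in $z$ with mean zero. By (C.2), each integration by parts gains a factor $\sigma(\Lambda)^{-1}$, while $z=O(\sigma(\Lambda))$. Hence $\int\zeta'\mathsf s\to0$, $\int\zeta'\mathsf sz\to0$ and $\int\zeta'\mathsf s^2\to\frac1{12}$. Using (C.3),

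$$\Sigma=M+\frac{\omega'^2}2-\frac1{24}-\frac12\int\zeta'\psi^2+\int\zeta'\psi\,(\vartheta*\nu)-\frac{\alpha^2D^2}2+o(1).\tag{C.5}$$

Since $\int\zeta'n=D+\int\zeta'\psi$, averaging (C.4) also gives

$$(1+\alpha)D=-\omega'+o(1).\tag{C.6}$$

In particular, $k$ is bounded.

### C.3 Second evaluation

Symmetrizing the double sum gives $\Sigma=\sum_w\zeta(w)p(w)+\frac12\sum_{w,w'}\Gamma(w,w')$, where

$$\Gamma(w,w')=\alpha\zeta(w)\zeta(w')+\zeta(w)(1-\zeta(w'))\vartheta(w-w')+\zeta(w')(1-\zeta(w))\vartheta(w'-w).$$

This kernel is regular on $\Omega\times\Omega$, and holomorphic in each variable on each half-cylinder. The singular interactions between complex roots have cancelled.

We may replace $p$ by its bulk part $p_0$, at a cost $O(e^{-2\Lambda}\sigma(\Lambda))$. On the positive real axis, (B.1) gives $p_0+\vartheta*\sigma=-\psi$. Applying (C.1) in each variable shows that $\iint\Gamma\,d\nu\,d\nu=\alpha D^2+o(1)$. Writing the root measure as $\sigma\,dx+\nu$, we obtain

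$$\Sigma=-\frac12\int\zeta'\psi^2+\int\Big(\zeta p_0(w)+\int\Gamma(w,x)\sigma(x)dx\Big)d\nu(w)+\frac{\alpha D^2}2+o(1).$$

Compare this with (C.5) and use (C.6). Since $\omega'^2/(2(1+\alpha))=h(\omega')$,

$$\int\Xi\,d\nu=M-\frac1{24}+h(\omega+k)+o(1),\tag{C.7}$$

where

$$\Xi(w)=\zeta p_0(w)+\int\Gamma(w,x)\sigma(x)dx-\int\zeta'(x)\psi(x)\vartheta(x-w)dx.$$

The function $\Xi$ is holomorphic on both half-cylinders of $\Omega$. For real $w$, integration by parts gives $\Xi=-\zeta\psi-K_\lambda*(\zeta\psi)$.

### C.4 Identification with the energy

Consider the strip $0\le y\le\lambda/2$. The function $\Psi=\zeta(x)\operatorname{Re}\psi(x+iy)$ vanishes on the upper edge and has zero normal derivative on the lower edge. Its Laplacian is supported over the window and is $O(\sigma(\Lambda))$.

For real $w$, the function

$$v_w(x+iy)=\frac12\ln\frac{\sinh(x+iy-i\lambda-w)\sinh(x-iy+i\lambda-w)}{\sinh(x+iy-w)\sinh(x-iy-w)}$$

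is harmonic in the strip and vanishes on the upper edge. On the lower edge, $\partial_yv_w=-\pi(\delta_w+K_\lambda(\cdot-w))$. Green's formula gives

$$\Xi(w)=\frac1\pi\iint v_w\,\nabla^2\Psi.$$

Both sides are holomorphic in $w$ on the half-cylinders, so this holds on all of $\Omega$. By conjugation symmetry, $\int v_w\,d\nu(w)=V$. Thus (B.11) gives

$$\int\Xi\,d\nu=\frac1\pi\iint\big(\ln|t|-b-\ln|1+\mathfrak a|\big)\nabla^2\Psi.$$

The term in $b$ is $O(e^{-\delta\Lambda}\sigma(\Lambda))=o(1)$.

The term in $\mathfrak a$ is also $o(1)$. For $y\ge\eta$, (B.7) gives $|\mathfrak a|\le Ce^{-\delta\sigma(\Lambda)}$, since $g_y$ is bounded on the window. For $0<y<\eta$, expand the logarithm in powers of $\mathfrak a$. By (C.2), two integrations by parts in $x$ bound the $j$th term by $Cj^{-3}\sigma(\Lambda)^{-1}$.

For the term in $t$, use (B.17). Up to relative errors $O(e^{-2\mu\Lambda})$, we have $Z^{-1}=\frac\pi Ne^{\mu(x+iy)}$ and $\psi=\frac{2N}\pi e^{-\mu(x+iy)}$. Therefore

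$$\int\Xi\,d\nu=-\frac{2\mathcal E}\pi\int(\zeta''-2\mu\zeta')\,dx\int_0^{\lambda/2}\cos^2\mu y\,dy+o(1)=\mathcal E+o(1).$$

With (C.7), this proves (5.1), apart from the sign of $k$.

### C.5 The sign of $k$

Fix $y\ge\eta$ in the range of (B.5) for the limiting parameters, and put $\phi(x)=1-\zeta(|x|)$. We integrate (B.11) against $\phi$ along $\mathbb R+iy$.

By (B.17), $\int\phi\ln|t|=o(1)$. By (B.7),

$$\ln|1+\mathfrak a|\le Ce^{-\delta\sigma}+Cg_y^2/\sigma,$$

so $\int\phi\ln|1+\mathfrak a|\le o(1)$. Hence $\int\phi\,(V+b)\ge-o(1)$.

On this line, $V=(L_{\lambda-y}-L_y)*\tilde\nu-G_{\lambda-y}+G_y$, and the kernel has integral $(\lambda-2y)(\pi-\lambda)$. Using (C.1) at $\pm\Lambda$ and (B.5), we obtain

$$(\lambda-2y)\Big((\pi-\lambda)(2m-N-2D)+\xi_1+\xi_2-\pi\Big)\ge\int\phi\,(G_{\lambda-y}-G_y)-o(1).\tag{C.8}$$

The summands of $G_a$ belonging to $w$ and $\bar w$ have total integral $2\pi\min(d(w),a,\pi-a)$. This is at least as large at $a=\lambda-y$ as at $a=y$. By the choice of $\Lambda$, replacing $\phi(x)$ by $\phi(\operatorname{Re}w)$ in each summand causes a total error $o(1)$. The right side of (C.8) is therefore at least $-o(1)$.

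By (C.6), the left side of (C.8) is $(\lambda-2y)\pi k+o(1)$. Since $k$ is an integer, $k\ge0$ for large $N$. This completes the proof of the Quantization Lemma. $\square$
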